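\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem,hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Val{\mathrm{Val}}
\def\lct{\mathrm{lct}}
\def\fk{\mathfrak}
\def\cal{\mathcal}
\def\bfQ{\mathbf{Q}}
\def\bfZ{\mathbf{Z}}
\def\bfR{\mathbf{R}}
\def\bfC{\mathbf{C}}
\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[The Jonsson--Musta\c{t}\u{a} conjecture over local fields]{The Jonsson--Musta\c{t}\u{a} conjecture over the real and $p$-adic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

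\begin{abstract}
Integrability exponents over $\bfR$ or $\bfQ_p$ only see the divisors that have rational points, and they differ in general from complex jumping numbers. We prove the strong Jonsson--Musta\c{t}\u{a} conjecture for these exponents, and for their analogues over every field of characteristic zero. We then show that the integrability exponent along $\bfR^n$ of an arbitrary plurisubharmonic germ is computed by a real quasi-monomial valuation. Both results rest on a perturbation theorem for non-Abhyankar valuations. Its proof uses no multiplier ideals, and it also gives a new proof of the original conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $X$ is a separated, regular, connected, excellent Noetherian scheme over a field $F$ of characteristic zero. We study the valuations on $X$ that can be seen from $F$-points, mainly for $F=\bfR$ and $F=\bfQ_p$. We begin with what is known when rational points play no role.

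\subsection{Background}

\subsubsection{The Jonsson--Musta\c{t}\u{a} conjecture}
Let $\fk a_\bullet$ be a graded sequence of ideals on $X$, and let $\fk q$ be a nonzero ideal. Jonsson and Musta\c{t}\u{a} \cite{JM12} showed that the asymptotic jumping number is
\begin{equation}\label{eq-lct}
\lct^{\fk q}(\fk a_\bullet)=\inf_v\frac{A(v)+v(\fk q)}{v(\fk a_\bullet)},
\end{equation}
where $A$ is the log discrepancy and $v$ runs through the real-valued valuations on $X$. They conjectured that, if the infimum is finite, some minimizer is quasi-monomial (weak version), and even that every minimizer is (strong version). They proved this in dimension two, building on \cite{FJ05}, and Xu \cite{Xu20} proved the weak version for $\fk q=\cal O_X$. Bao, Guan and L.~Zhou \cite{BGZ25} introduced algebraic Zhou valuations and showed that the weak version holds if and only if all of these are quasi-monomial. Recently Bao, Guan, Mi, Sun, Yuan and X.~Zhou \cite{BGMSYZ} proved both versions, using the strong openness theorem \cite{GZ15soc} and Skoda's $L^2$ division theorem.

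The motivation is analytic. By Boucksom, Favre and Jonsson \cite{BFJ08}, the integrability exponent of a plurisubharmonic (psh) germ on $\bfC^n$ is given by a formula like \eqref{eq-lct}. A quasi-monomial minimizer then gives lower bounds for the volumes of sublevel sets \cite{JM14}. These bounds were conjectured in \cite{DK01,JM14} and proved by Guan and X.~Zhou \cite{GZ15eff}.

\subsubsection{Integrability over local fields}
Suppose that $F$ is a local field with normalized absolute value $|\cdot|$, and that $X$ is a smooth $F$-variety. For nonzero ideals $\fk a$ and $\fk q$, let $c_F^{\fk q}(\fk a)$ be the supremum of the numbers $c$ such that $|\fk q|\,|\fk a|^{-c}$ is locally integrable on $X(F)$. If $E_i$ are the components of the divisor on a log resolution of $\fk a\cdot\fk q$, a change of variables gives (cf. \cite{Igu00,Sai07})
\begin{equation}\label{eq-cF}
c_F^{\fk q}(\fk a)=\min_{E_i(F)\ne\emptyset}\frac{A(\ord_{E_i})+\ord_{E_i}(\fk q)}{\ord_{E_i}(\fk a)}.
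\end{equation}
The condition $E_i(F)\neq\emptyset$ matters. For $\fk q=\cal O_X$ and $\fk a=(x_1^2+\dots+x_n^2)$ with $n\ge3$, the complex exponent is $1$ and is computed by the quadric. The real exponent is $n/2$ and is computed by the order at the origin. Real exponents also lack basic properties of complex ones, such as semicontinuity in families \cite{Var76}.

For a graded sequence or a psh function there is no log resolution, and one may ask what replaces \eqref{eq-cF}. The results above do not answer this, since a valuation that is minimal among the real ones need not be minimal among all valuations.

\subsection{$F$-valuations and main results}

Recall that $F$ is \emph{existentially closed} in an extension $E$ if every finitely generated $F$-subalgebra of $E$ has an $F$-algebra homomorphism to $F$.

\begin{definition}\label{def-Fval}
A valuation $v$ on $X$ is an \emph{$F$-valuation} if $F$ is existentially closed in its residue field $\kappa(v)$. We define $\lct_F^{\fk q}(\fk a_\bullet)$ by \eqref{eq-lct}, with $v$ running through the $F$-valuations with $v(\fk a_\bullet)>0$. An $F$-valuation attaining the infimum is said to \emph{compute} it.
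\end{definition}

Thus $\ord_E$ is an $F$-valuation when the $F$-points of the divisor $E$ are Zariski dense. For $F=\bfR$ the condition means that $\kappa(v)$ is formally real, and we call $v$ \emph{real}. For algebraically closed $F$ there is no condition. A field is \emph{large} \cite{Pop96} if every smooth irreducible variety with a rational point has a Zariski dense set of them. Local fields are large, and in the situation of \eqref{eq-cF} one has $c_F^{\fk q}(\fk a)=\lct_F^{\fk q}(\fk a)$ (Lemma~\ref{lem-Fval}).

\begin{theorem}[=Theorem~\ref{thm-JM}]\label{thm-A}
Let $\fk q$ be a nonzero ideal and $\fk a_\bullet$ a graded sequence of ideals on $X$ with $\lct_F^{\fk q}(\fk a_\bullet)<\infty$.
\begin{enumerate}
\item Every $F$-valuation computing $\lct_F^{\fk q}(\fk a_\bullet)$ is quasi-monomial.
\item If $F$ is large, such a valuation exists, and $\lct_F^{\fk q}(\fk a_\bullet)=\sup_m m\cdot\lct_F^{\fk q}(\fk a_m)$.
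\end{enumerate}
\end{theorem}

So on a smooth variety over any local field of characteristic zero, a finite asymptotic exponent $\sup_m m\cdot c_F^{\fk q}(\fk a_m)$ is computed by a monomial valuation along a stratum with rational points.

The second result concerns a psh germ $\varphi\not\equiv-\infty$ at the origin $o\in\bfC^n$. For a nonzero ideal $\fk q\subseteq\bfR\{x_1,\dots,x_n\}$, put
\[
c_{\bfR}^{\fk q}(\varphi)\coloneqq\sup\big\{c\ge0\colon |\fk q|e^{-c\varphi}\text{ is integrable on }\bfR^n\text{ near }o\big\}.
\]
For a real valuation $v$ on $\Spec\bfR\{x\}$, let $v(\varphi)=\lim_{t\to\infty}v(\cal J(t\varphi)_o)/t$, where $\cal J$ is the usual complex multiplier ideal (see Section~\ref{sec-analytic}).

\begin{theorem}[=Theorem~\ref{thm-analytic}]\label{thm-B}
Suppose that $\varphi$ has positive Lelong number at $o$, and let $c=c_{\bfR}^{\fk q}(\varphi)$.
\begin{enumerate}
\item We have $c=\min_v\big(A(v)+v(\fk q)\big)/v(\varphi)$, where $v$ runs through the real valuations with $A(v)<\infty$ and $v(\varphi)>0$. Every minimizer is quasi-monomial.
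\item For every small neighborhood $U$ of $o$ in $\bfR^n$,
\[
\liminf_{r\to0}\ r^{-1}\Vol\{x\in U\colon c\varphi-\log|\fk q|<\log r\}>0.
\]
In particular, $|\fk q|e^{-c\varphi}$ is not integrable on $U$.
\end{enumerate}
\end{theorem}

Although $\bfR^n$ has measure zero in $\bfC^n$, the exponent of $\varphi$ along it is therefore determined by the complex multiplier ideals of $\varphi$.

Both theorems come from a statement about a single valuation. A \emph{weight} on a function field is a decreasing limit, suitably bounded below, of functions $v\mapsto\frac1m\min_iv(f_i)$ (Definition~\ref{def-weight}). We write $A(v,\omega)$ for the log discrepancy relative to a top-degree form $\omega$.

\begin{theorem}[=Theorem~\ref{thm-flex}]\label{thm-C}
Let $K$ be a finitely generated extension of a field $k$ of characteristic zero, and let $v$ be a non-Abhyankar valuation of $K/k$ with $A(v,\omega)<\infty$. For all weights $\varphi_1,\dots,\varphi_r$ and all $\eps>0$, there is a valuation $w$ of $K/k$ such that:
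\begin{enumerate}
\item $g\coloneqq A(v,\omega)-A(w,\omega)$ satisfies $0<g\le\eps$;
\item $|\varphi_i(w)-\varphi_i(v)|\le\eps g$ for all $i$;
\item $\kappa(w)$ embeds over $k$ in a purely transcendental extension of $\kappa(v)$.
\end{enumerate}
\end{theorem}

Condition (3) is what preserves rational points. Condition (2) is two-sided, so $v$ cannot be a local minimum of $A+\Psi(\varphi_1,\dots,\varphi_r)$ for any Lipschitz function $\Psi$. Forgetting (3), we recover the strong conjecture proved in \cite{BGMSYZ}; we do not use that paper. Characteristic zero is essential to our argument, already in Lemma~\ref{lem-A}, and we prove nothing over $\mathbf F_q((t))$.

The proof of Theorem~\ref{thm-C} is an induction on the dimension. We present $v$ as a limit of shrinking discs on a line over a valuation $y$ of a smaller field. If no weight keeps a positive slope along these discs, we enlarge the disc. Otherwise $y$ is again non-Abhyankar. We then perturb $y$ and follow the discs, using invariants of binary forms.

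Several ideas come from earlier work. Our formula for $A(v,\omega)$ is a form of Temkin's K\"ahler seminorm \cite{Tem16}, and the discs are points of the Berkovich line \cite{Ber90}. The reduction to a line uses Kuhlmann's implicit constant fields \cite{Kuh04}. Proposition~\ref{prop-max} is an analogue of the minimum principles of Kiselman and Berndtsson \cite{Kis78,Bern98}, and its first step is a case of the non-Archimedean Kempf--Ness theorem \cite{Bur92}. The passage from Theorem~\ref{thm-B}(1) to (2) follows \cite{JM14}.

\subsection*{Organization}
Section~\ref{sec-prelim} collects facts on $F$-valuations and log discrepancies, and Section~\ref{sec-weights} introduces weights. Sections~\ref{sec-max} and~\ref{sec-atoms} study weights on a line. Theorems~\ref{thm-C}, \ref{thm-A} and~\ref{thm-B} are proved in Sections~\ref{sec-flex}, \ref{sec-JM} and~\ref{sec-analytic}.

\subsection*{Notations and Conventions}
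\begin{itemize}[leftmargin=1em]
\item Valuations are additive and real-valued unless stated otherwise. For a field $K\supseteq k$, $\Val(K)$ is the set of valuations of $K$ that are trivial on $k$. The value group of $v$ is $\Gamma_v$.
\item A valuation of $K$ is always extended in some fixed way to an algebraic closure $K^a$, and $K^h\subseteq K^a$ is the henselization. We use the basic theory of henselian fields \cite{EP05}. In particular, in residue characteristic zero they have no proper immediate algebraic extension.
\item On $X$, the relation $w\ge v$ means that $w(\fk a)\ge v(\fk a)$ for all ideals $\fk a$. Log-smooth pairs $(Y,D)$ and the retractions $r_{Y,D}$ are as in \cite{JM12}.
\end{itemize}

\section{Preliminaries}\label{sec-prelim}

\subsection{The space of valuations}
We use the following facts from \cite[Sections 3--5]{JM12}.
\begin{enumerate}[label=\textup{(V\arabic*)}]
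\item\label{V1} $A(v)=\sup_{(Y,D)}A(r_{Y,D}(v))$, and $A(r_{Y,D}(v))=v(K_{Y/X}+D)$. The function $A$ is lower semicontinuous for pointwise convergence, and $v(\fk a)\le A(v)/\lct(\fk a)$ for every nonzero ideal $\fk a$.
\item\label{V2} A valuation is quasi-monomial if and only if it is Abhyankar. In that case it is monomial, with $\bfQ$-linearly independent weights, at the generic point of a stratum of every sufficiently high log-smooth pair.
\item\label{V3} Let $\xi\in X$. Restriction is a bijection from the valuations of finite log discrepancy centered at the closed point of $\Spec\widehat{\cal O}_{X,\xi}$ to those centered at $\xi$. It preserves $A$, value groups, residue fields, the order $\ge$ and quasi-monomiality.
\end{enumerate}

\subsection{$F$-valuations}

\begin{lemma}\label{lem-Fval}
\begin{enumerate}
\item If $F$ is existentially closed in $E$, it is so in every subextension of a purely transcendental extension of $E$.
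\item If $F$ is large, the set $\cal K$ of $F$-valuations on $X$ with $A(v)+v(\fk q)\le1$ is compact.
\item If $X$ is a smooth variety over a local field $F$, then $c_F^{\fk q}(\fk a)=\lct_F^{\fk q}(\fk a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) holds because $F$ is infinite.

(2) By \ref{V1} and Tychonoff's theorem on each member of a finite affine cover, the set of all valuations with $A(v)+v(\fk q)\le 1$ is compact. Let $v$ be the limit of $F$-valuations $v_j$ along an ultrafilter. The functions $f$ with $v_j(f)\ge0$ for almost all $j$ form a valuation ring $\cal O$ with $\fk m_v\subseteq\cal O\subseteq\cal O_v$. Its residue field embeds in the ultraproduct of the $\kappa(v_j)$, so $F$ is existentially closed in it. Write a finitely generated subextension of $\kappa(v)$ as $F(Z)$, with $Z$ smooth and projective. The valuation ring $\cal O/\fk m_v$ of $\kappa(v)$ has a center on $Z$, so $Z(F)\ne\emptyset$. As $F$ is large, $Z(F)$ is dense. Hence $v$ is an $F$-valuation.

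(3) In \eqref{eq-cF}, $\ord_{E_i}$ is an $F$-valuation when $E_i(F)\ne\emptyset$. Conversely, every $E_i$ containing the center of an $F$-valuation $v$ has an $F$-point, and $A(v)\ge\sum_iv(E_i)A(\ord_{E_i})$.
\end{proof}

\subsection{Log discrepancy relative to a form}
Let $K/k$ be finitely generated of transcendence degree $n$, with $k$ of characteristic zero, and let $0\ne\omega\in\Omega^n_{K/k}$. For a transcendence basis $f=(f_1,\dots,f_n)$, write $\dlog f=\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_n}{f_n}$. For $v\in\Val(K)$, define
\[
A(v,\omega)\coloneqq\sup_f v(\omega/\dlog f)\in(-\infty,+\infty].
\]
Clearly $A(v,h\omega)=A(v,\omega)+v(h)$ for $h\in K^*$.

\begin{lemma}\label{lem-A}
\begin{enumerate}
\item If $v$ has a center on a smooth model $X$ of $K$, and $\omega$ generates $\Omega^n_X$ there, then $A(v,\omega)=A(v)$.
\item If $v'$ extends $v$ to a finite extension $K'/K$, then $A(v',\omega)=A(v,\omega)$.
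\item Let $K=K_0(z)$, $y=v|_{K_0}$ and $\omega=\omega_0\wedge dz$, with $\omega_0$ a top-degree form on $K_0$. Then
\[
A(v,\omega)=A(y,\omega_0)+\lambda(v),\qquad\text{where }\lambda(v)\coloneqq\sup_{a\in K_0^a}v(z-a).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a smooth model on which $v$ has a center, with a simple normal crossing divisor $D$. At the center, $\Omega^n_Y(\log D)$ has a generator $\omega_Y$ of the form $\dlog f$, so $v(\omega/\omega_Y)\le A(v,\omega)$. Given a transcendence basis $f'$ of $K'$, choose $(Y,D)$ so that over $Y\setminus D$ the normalization $Y'$ of $Y$ in $K'$ is \'etale and the $f'_i$ are units. All ramification is tame, so $\dlog f'/\omega_Y$ has no pole in codimension one near the center of $v'$. Hence it is regular there, and $v'(\omega/\dlog f')\le v(\omega/\omega_Y)$. This proves (2). For $K'=K$ it shows that $A(v,\omega)=\sup v(\omega/\omega_Y)$, which gives (1) by \ref{V1}.

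In (3), we may replace $K_0$ by finite extensions, by (2). Bases of the form $(f_0,z-a)$ give the inequality $\ge$. For the converse, fix a basis $f$ and assume that $f_i=c_i\prod_l(z-a_l)^{e_{il}}$ with $c_i,a_l\in K_0$. Let $a$ be one of the $a_l$ that maximizes $v(z-a_l)$. For $a_l\neq a$,
\[
\dlog(z-a_l)=\frac{z-a}{z-a_l}\dlog(z-a)+\frac{a-a_l}{z-a_l}\dlog(a-a_l),
\]
and both coefficients lie in $\cal O_v$. So $\dlog f$ is an $\cal O_v$-linear combination of forms $\dlog f_0\wedge\dlog(z-a)$, with $f_0$ a transcendence basis of $K_0$. Therefore $v(\omega/\dlog f)\le A(y,\omega_0)+v(z-a)$.
\end{proof}

\section{Weights and flexible valuations}\label{sec-weights}

For a nonzero finite-dimensional $k$-subspace $W$ of a field $K$, put $v(W)=\min_{f\in W}v(f)$. Since $k$ is infinite, a general $f\in W$ attains the minimum for any given finite set of valuations.

\begin{definition}\label{def-weight}
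An \emph{elementary weight} on $K$ is a function $v\mapsto v(W)/m$ on $\Val(K)$, with $m$ a positive integer. A \emph{weight} is the pointwise limit $\varphi$ of a decreasing sequence of elementary weights $\varphi_j=v(W_j)/m_j$, $j\ge1$, all bounded below by one elementary weight $v(W_0)/m_0$.
\end{definition}

Sums, minima and nonnegative rational multiples of weights are weights. A weight on $K$ gives one on any larger field. If $K/K'$ is finite and $\varphi$ is a weight on $K$, then
\[
N\varphi(v')\coloneqq\sum_{\sigma\colon K\to K'^a}\varphi(v'\circ\sigma)
\]
is a weight on $K'$. Indeed, $N$ takes the elementary weight defined by $W$ to the one defined by the span of the norms of the elements of $W$.

For the rest of this section, all fields are finitely generated over $k$.

\begin{definition}
A valuation $v\in\Val(K)$ with $A(v,\omega)<\infty$ is \emph{flexible} if, for all weights $\varphi_1,\dots,\varphi_r$ and all $\eps>0$, some $w\in\Val(K)$ satisfies conditions \textup{(1)--(3)} of Theorem~\ref{thm-C}.
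\end{definition}

The functions $v\mapsto v(h)$, for $h\in K^*$, are weights. Adding them to the list shows that flexibility does not depend on $\omega$, and that $w$ can be taken in any given neighborhood of $v$.

\begin{lemma}\label{lem-hensel}
Let $K/K'$ be finite, and let $v\in\Val(K)$ be nontrivial, with restriction $v'$. If $K\subseteq K'^h$, then $v$ is flexible if and only if $v'$ is.
\end{lemma}

\begin{proof}
We have $\kappa(v)=\kappa(v')$. Take $\omega$ on $K'$. If $v$ is flexible, so is $v'$, by restriction and Lemma~\ref{lem-A}(2).

Conversely, exactly one embedding $\sigma\colon K\to K'^a$ induces $v$. By the approximation theorem, there are $h\in K^*$ and $\delta>0$ such that $v'(\sigma h)>\delta$ for this embedding and $v'(\sigma h)<-\delta$ for all others. This condition on the Newton polygon of the characteristic polynomial of $h$ is open. So for $w'$ near $v'$, exactly one embedding $\sigma_0$ has $w'(\sigma_0h)>\delta$, and all others have $w'(\sigma h)<-\delta$. The decomposition group of $w'$ fixes $\sigma_0$. Hence $w=w'\circ\sigma_0$ has residue field $\kappa(w')$.

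Let $\varphi$ be a weight on $K$. It lies between two elementary weights, so Newton polygons give a bound $|\varphi(w'\circ\sigma)|\le C$ for all $\sigma$ and all $w'$ near $v'$. Let $M\ge C/\delta$ be an integer, and let $\ell$ be the weight $u\mapsto Mu(h)$ on $K$. Then, near $v'$,
\[
\varphi(w)=N\big(\min\{\varphi,\ell\}\big)(w')-N\big(\min\{0,\ell\}\big)(w').
\]
This is a difference of two weights on $K'$, and $A(w,\omega)=A(w',\omega)$. So if $v'$ is flexible, $v$ is flexible.
\end{proof}

\section{Maximizing over discs}\label{sec-max}

In this section $K_0$ is any field containing $k$, and $K=K_0(z)$.

\subsection{Discs and polynomial weights}
Let $y\in\Val(K_0)$, $a\in K_0^a$ and $s\in\bfR$. The \emph{disc} with center $a$ and \emph{depth} $s$ is the valuation $B=y_{a,s}$ of $K_0^a(z)$ given by
\[
y_{a,s}\Big(\sum_i c_i(z-a)^i\Big)=\min_i\big(y(c_i)+is\big).
\]
Note that $\lambda(B)=s$. If $a\in K_1$, where $K_1/K_0$ is algebraic, the residue field of $B$ on $K_1(z)$ is that of $K_1$ or a simple transcendental extension of it. We evaluate weights on the restriction of $B$ to $K$.

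The \emph{join} of $y_{a,s}$ and $y_{a',s'}$ is the smallest disc containing both, namely $y_{a,s''}$ with $s''=\min\{s,s',y(a-a')\}$. The two discs are \emph{disjoint} if $s''<\min\{s,s'\}$. If $B$ strictly contains $B'$, the \emph{slope} of a function $\varphi$ from $B$ to $B'$ is
\[
\big(\varphi(B')-\varphi(B)\big)/\big(\lambda(B')-\lambda(B)\big).
\]

A weight on $K$ is \emph{polynomial of degree $\le d$} if it can be defined by spaces $W_j\subseteq K_0[z]$, $j\ge0$, of polynomials of degree $\le dm_j$.

\begin{lemma}\label{lem-poly}
Every weight on $K$ is a difference of polynomial weights. If $\varphi$ is polynomial of degree $\le d$, then:
\begin{enumerate}
\item $s\mapsto\varphi(y_{a,s})$ is concave, with slopes in $[0,d]$;
\item if $B_1,B_2$ are disjoint with join $B$, the slopes of $\varphi$ from $B$ to $B_1$ and to $B_2$ have sum at most $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
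Let $h\in K_0[z]$ be a common denominator of $W_0$. Evaluate the inequality $v(W_j)/m_j\ge v(W_0)/m_0$ at the valuations that are trivial on $K_0$. It shows that $h^{m_j}W_j^{m_0}$ consists of polynomials of degree $O(m_j)$. So $\varphi+v(h)/m_0$ is polynomial.

For $f=c\prod_\rho(z-\rho)$ we have $y_{a,s}(f)=y(c)+\sum_\rho\min\{s,y(a-\rho)\}$. Each root contributes to at most one of the two slopes in (2). This gives (1) and (2) for a single polynomial. They follow for $W_j$ by choosing a general $f\in W_j$, and for $\varphi$ by passing to the limit.
\end{proof}

\subsection{The maximum over a fiber}
Call a polynomial weight $\chi$ of degree $\le2$ \emph{admissible} if $W_1$ contains a nonzero polynomial of degree $<m_1$ and one of degree $>m_1$. A polynomial $f$ with leading coefficient $c$ satisfies $y_{a,s}(f)\le y(c)+s\deg f$. So for each $y$ there are constants $C,\delta>0$ with
\begin{equation}\label{eq-proper}
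\chi_j(y_{a,s})-s\le C-\delta|s|\qquad\text{for all }a,\ s\text{ and }j\ge1 .
\end{equation}
We define
\[
V_\chi(y)\coloneqq\sup_{a,s}\big(\chi(y_{a,s})-s\big).
\]

\begin{proposition}\label{prop-max}
Let $\chi$ be admissible.
\begin{enumerate}
\item $V_\chi$ is a weight on $K_0$. It is the decreasing limit of elementary weights whose spaces are spanned by values of rational polynomials at the coefficients of elements of $W_j$. In particular, it is compatible with extensions of $K_0$.
\item The supremum is unchanged if $a$ is required to lie in the henselization of $(K_0,y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $G=\chi-\lambda$ and $G_j=\chi_j-\lambda$. By Lemma~\ref{lem-poly}, these functions have slopes in $[-1,1]$, and their two slopes at the join of disjoint discs have sum $\le0$. So for any two discs with join $B$,
\begin{equation}\label{eq-join}
G(B)\ge\min\{G(B_1),G(B_2)\},
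\end{equation}
and likewise for $G_j$.

\emph{Step 1: a single space.} Fix $j$, and write $W=W_j$ and $m=m_j$. View a basis $f=(f_1,\dots,f_l)$ of $W$ as a system of binary forms of degree $2m$. Choose $\mathrm{SL}_2$-invariants $P_1,\dots,P_e$ of such systems, with rational coefficients and of one degree $N$, whose common zeros form the null cone. We claim that
\begin{equation}\label{eq-inv}
\sup_BG_j(B)=\frac1{Nm}\min_iy\big(P_i(f)\big).
\end{equation}
Extend $y$ to an algebraically closed field with value group $\bfR$, and allow centers in this field. Every disc can be enlarged, without changing its value on any $f_i$, until it contains a root of some $f_i$. So the supremum is unchanged, and by \eqref{eq-proper} it is attained.

If $y(t)=s$, the system $\tilde f=t^{-m}f(a+tz)$ is an $\mathrm{SL}_2$-transform of $f$, and the least value of its coefficients is $mG_j(y_{a,s})$. Since $P_i(\tilde f)=P_i(f)$, this gives $\le$ in \eqref{eq-inv}.

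Now take a maximizing disc. Scale $\tilde f$ so that the least value of its coefficients is $0$, and reduce it to the residue field. If the reduced forms had a common zero of multiplicity $>m$ at a finite point, shrinking the disc slightly towards that point would increase $G_j$. If they had one at infinity, enlarging the disc slightly would increase $G_j$. So they have no such zero. By the Hilbert--Mumford criterion \cite{MFK94}, some $P_i$ does not vanish at the reduced system. This proves \eqref{eq-inv}.

\emph{Step 2: the limit.} Let $B_j$ maximize $G_j$, and let $V$ be the limit of the decreasing sequence $G_j(B_j)$. Then $V\ge V_\chi(y)$, and $G_j(B_l)\ge V$ for $l\ge j$. By \eqref{eq-join}, $G_j\ge V$ at the join of finitely many of the discs $B_l$, $l\ge j$. By \eqref{eq-proper}, the depths of these joins lie in a fixed bounded interval. So there is a smallest disc $O_j$ containing all $B_l$ with $l\ge j$, and $G_j(O_j)\ge V$. The discs $O_j$ are nested, and their depths $s_j$ increase to a finite limit $s_\infty$. For $l\ge j$,
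\[
G_l(O_j)\ge G_l(O_l)-(s_l-s_j)\ge V-(s_\infty-s_j).
\]
Letting $l\to\infty$ and then $j\to\infty$ gives $V_\chi(y)=V$. Finally, $V_\chi(y)\ge y_{0,0}(W_0)/m_0$, which is an elementary weight on $K_0$. This proves (1).

\emph{Step 3: centers.} The conjugates of a disc $y_{a,s}$ over $K_0^h$ have the same restriction to $K$, hence the same value of $G$. By \eqref{eq-join}, $G$ is at least as large at their join. The join contains the average of the conjugates of $a$, which lies in $K_0^h$. This proves (2).
\end{proof}

\section{Atoms of weights}\label{sec-atoms}

Let $K=K_0(z)$, $v\in\Val(K)$ and $y=v|_{K_0}$. In this section we assume that $v$ is of \emph{limit type}: the supremum $\Lambda=\lambda(v)$ is finite and is not attained. This forces $y$ to be nontrivial.

For $s<\Lambda$, let $v_s=y_{a,s}$, where $a$ is any element with $v(z-a)\ge s$. We call the nested discs $v_s$ the \emph{path} to $v$. For $\rho\in K_0^a$ we have $v_s(z-\rho)=\min\{s,v(z-\rho)\}$. So a polynomial weight $\varphi$ of degree $\le d$ satisfies $0\le\varphi(v)-\varphi(v_s)\le d(\Lambda-s)$. The \emph{atom} of $\varphi$ at $v$ is the final slope
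\[
c(\varphi)\coloneqq\lim_{s\to\Lambda}\frac{\varphi(v)-\varphi(v_s)}{\Lambda-s}\in[0,d].
\]
It exists by concavity, and it is additive in $\varphi$.

\begin{lemma}\label{lem-tip}
If $\chi$ is admissible and $c(\chi)>1$, then $V_\chi(y)=\chi(v)-\Lambda$, and every $v_s$ has a center in $K_0^h$.
\end{lemma}

\begin{proof}
The function $G=\chi-\lambda$ is strictly increasing along the path, with limit $\chi(v)-\Lambda$. A disc $B=y_{a,s}$ off the path has $s'\coloneqq v(z-a)<s$. It is disjoint from $v_t$ for $s'<t<\Lambda$, with join $v_{s'}$. The slope of $G$ from $v_{s'}$ to $v_t$ is positive, so its slope to $B$ is negative by Lemma~\ref{lem-poly}(2). Thus $G(B)<G(v_{s'})$, which gives the value of $V_\chi(y)$.

The same inequality shows that $v_s$ is the only disc of depth $s$ on which $G$ takes the value $G(v_s)$. So $v_s$ equals its conjugates over $K_0^h$, and it contains the average of the conjugates of any of its centers.
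\end{proof}

Call a polynomial weight $\psi$ \emph{concentrated} at $v$ if it has degree $\le d$ for some $d<2$, if $c(\psi)>1$, and if $W_1$ contains a nonzero element of $K_0$ and a polynomial of degree $>m_1$. Adding to $\psi$ small nonnegative rational multiples of finitely many polynomial weights gives an admissible weight with atom $>1$.

Let $L=K_0^a\cap K^h$. For $a\in K_0^a$, the average $a'$ of the conjugates of $a$ over $K^h$ lies in $L$ and satisfies $v(z-a')\ge v(z-a)$. So every $v_s$ has a center in $L$.

\begin{lemma}\label{lem-conc}
Suppose that $L$ has value group $\Gamma_v$, and that some polynomial weight $\varphi$ has atom $c>0$. After replacing $K_0$ by a finite extension inside $L$ and making an affine change of the coordinate $z$, there is a weight concentrated at $v$.
\end{lemma}

\begin{proof}
Choose $t\in L$ such that $s_0=v(t)<\Lambda$ and the slopes of $\varphi(v_s)$ on $[s_0,\Lambda)$ are at most $\frac65c$. Choose $a\in L$ with $v(z-a)\ge s_0+\frac9{10}(\Lambda-s_0)$. Adjoin $a$ and $t$ to $K_0$, and replace $z$ by $(z-a)/t$. Now $\Lambda>0$, $v_0=y_{0,0}$ and $v(z)\ge\frac9{10}\Lambda$.

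Let $\gamma(y')=\varphi(y'_{0,0})$. This is the weight on $K_0$ defined by the coefficients of the spaces $W_j$. Pick a rational number $d$ with $\frac43c<d<2c$, and $h\in K_0^*$ with $y(h)>\varphi(v)$. Then
\begin{equation}\label{eq-strict}
\varphi(v)\le\gamma(y)+\tfrac65c\Lambda<\gamma(y)+d\,v(z).
\end{equation}
Replacing $W_j$ by a power, assume that $dm_j\in\bfZ$. Let $W'_j$ be spanned by $h^{m_j}$, by the truncations modulo $z^{dm_j}$ of the elements of $W_j$, and by the products of $z^{dm_j}$ with their coefficients. For $w\in\Val(K)$,
\[
\frac{w(W'_j)}{m_j}=\begin{cases}\min\{\varphi_j(w),\ \gamma_j(w|_{K_0})+d\,w(z),\ w(h)\}&\text{if }w(z)\ge0,\\ \min\{\gamma_j(w|_{K_0})+d\,w(z),\ w(h)\}&\text{if }w(z)<0.\end{cases}
\]
This sequence decreases in $j$ and is bounded below by $\min\{\gamma+d\min\{0,w(z)\},w(h)\}$. So it defines a polynomial weight $\varphi'$ of degree $\le d$. By \eqref{eq-strict}, $\varphi'(v_s)=\varphi(v_s)$ for $s$ near $\Lambda$, so $c(\varphi')=c>d/2$. Any rational multiple $b\varphi'$ with $1/c<b<2/d$ is concentrated.
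\end{proof}

The next proposition makes the induction work. Its proof plays the concavity of $V_\chi$ against the integrality of exponents.

\begin{proposition}\label{prop-noatom}
If $K_0/k$ is finitely generated and $y$ is Abhyankar, then no weight is concentrated at $v$.
\end{proposition}

\begin{proof}
Suppose that $\psi$ is concentrated at $v$, of degree $\le d<2$. Fix a rational number $\tau$ with $0<\tau<\min\{1,2-d\}$.

\emph{Step 1: expansions.} By \ref{V2}, there is a smooth model $Y$ of $K_0$ on which $y$ is monomial in parameters $t=(t_1,\dots,t_r)$ at a point $\xi$, with $\bfQ$-linearly independent weights $\alpha\in\bfR_{>0}^r$. We may assume that the coefficients of $W_0$ lie in $\cal O_{Y,\xi}[1/t]$, where $1/t$ stands for $1/(t_1\cdots t_r)$. Then so do the coefficients of every $W_j$, as one sees by evaluating $\psi_j\ge v(W_0)/m_0$ at $(\ord_P)_{0,0}$ for the prime divisors $P$ through $\xi$. Write $R=\widehat{\cal O}_{Y,\xi}=\kappa[[t]]$, with a coefficient field $\kappa\supseteq k$.

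The completion of $(K_0,y)$ contains $K_0^h$ and $R$. The Laurent polynomials over $\kappa$ are dense in it, because distinct monomials have distinct values. By Lemma~\ref{lem-tip}, $v_s$ has a center that is a Laurent polynomial. It is unique if we discard its terms of value $\ge s$. These centers are the truncations of one series
\[
\sum_{i\ge1}c_it^{\beta_i},\qquad c_i\in\kappa^*,\quad\beta_i\in\bfZ^r,\quad\langle\alpha,\beta_1\rangle<\langle\alpha,\beta_2\rangle<\dots<\Lambda,
\]
which has finitely many terms below each $s<\Lambda$. The series is infinite, since otherwise $\Lambda$ would be attained. So $\langle\alpha,\beta_i\rangle\to\Lambda$. Let $b_i$ be the sum of the first $i$ terms.

The $\beta_i$ are distinct. Hence for some $u=\pm(0,\dots,1,\dots,0)$, the integers $n_i=\langle u,\beta_i\rangle$ are unbounded below. For $\delta$ in a fixed small interval around $0$, let $y^\delta$ be the monomial valuation of $\mathrm{Frac}\,R$ with weights $\alpha^\delta=\alpha+\delta u$. Over this field, consider the admissible weights $\psi$ and $\chi^i(w)=\psi(w)+\tau w(z-b_i)$, and put
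\[
U(\delta)=V_\psi(y^\delta),\qquad U_i(\delta)=V_{\chi^i}(y^\delta).
\]
For $f\in R[1/t]$, the function $\delta\mapsto y^\delta(f)$ is concave. So $U$ and $U_i$ are finite and concave, by Proposition~\ref{prop-max}(1). For the same reason, $\psi(y^\delta_{b,s})$ is concave, hence continuous, in $(\delta,s)$ for every Laurent polynomial $b$.

\emph{Step 2: the germ of $U_i$ at $0$.} Put $s(\delta)=\langle\alpha^\delta,\beta_{i+1}\rangle$. For $s$ near $\Lambda$ we have $v_s(z-b_i)=s(0)$. So Lemma~\ref{lem-tip} gives $U_i(0)\ge U(0)+\tau s(0)$. We claim that
\begin{equation}\label{eq-germ}
U_i(\delta)\le U(\delta)+\tau s(\delta)\qquad\text{for $\delta$ near $0$ (depending on $i$).}
\end{equation}
Let $B_\delta$ be the disc over $y^\delta$ with center $b_i$ and depth $s(\delta)$. It also has center $b_{i+1}$. Let $B'_\delta$ have center $b_{i+1}$ and depth $s(\delta)+s'$, where $s'>0$ is small and fixed. The discs $B_0$ and $B'_0$ lie on the path. So the slope of $\psi$ from $B_\delta$ to $B'_\delta$ exceeds $1$ for $\delta=0$, and hence for $\delta$ near $0$.

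Let $B$ be a disc over $y^\delta$. If $B(z-b_i)\le s(\delta)$, then clearly $\chi^i(B)-\lambda(B)\le U(\delta)+\tau s(\delta)$. Otherwise $B$ and $B'_\delta$ are disjoint with join $B_\delta$. By Lemma~\ref{lem-poly}(2), the slope of $\chi^i$ from $B_\delta$ to $B$ is then at most $d-1+\tau<1$. So $\chi^i-\lambda$ is smaller at $B$ than at $B_\delta$, and the first case applies to $B_\delta$. This proves \eqref{eq-germ}.

Equality holds in \eqref{eq-germ} at $\delta=0$. Since $U_i$ lies below its right tangent at $0$, we get
\begin{equation}\label{eq-tangent}
U_i(\delta)\le U(0)+\delta U'(0^+)+\tau\langle\alpha^\delta,\beta_{i+1}\rangle
\end{equation}
for all $i$ and all $\delta>0$ in our fixed interval.

\emph{Step 3: the contradiction.} Fix $\delta>0$ so small that $U(\delta)>U(0)+\delta U'(0^+)-\tau\delta/2$. Then fix a disc $B$ over $y^\delta$ with
\[
\psi(B)-\lambda(B)>U(0)+\delta U'(0^+)-\tau\delta/2 .
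\]
Testing $U_i(\delta)$ on $B$ and using \eqref{eq-tangent}, we obtain for every $i$
\begin{equation}\label{eq-contra}
\min\Big\{B(z),\ \min_{l\le i}\langle\alpha^\delta,\beta_l\rangle\Big\}\le B(z-b_i)<\Lambda+\delta n_{i+1}+\frac\delta2 .
\end{equation}
Choose $i$ such that $n_{i+1}$ is very negative and smaller than $n_1,\dots,n_i$. If $l\le i$ and $\langle\alpha,\beta_l\rangle\ge\Lambda-\delta/2$, then
\[
\langle\alpha^\delta,\beta_l\rangle\ge\Lambda-\frac\delta2+\delta(n_{i+1}+1)=\Lambda+\delta n_{i+1}+\frac\delta2 .
\]
The other terms on the left of \eqref{eq-contra} belong to a finite set that does not depend on $i$. They also exceed the right side when $n_{i+1}$ is negative enough. This contradicts \eqref{eq-contra}.
\end{proof}

\section{Non-Abhyankar valuations are flexible}\label{sec-flex}

\begin{theorem}\label{thm-flex}
Let $K/k$ be finitely generated, of characteristic zero. Every non-Abhyankar $v\in\Val(K)$ with $A(v,\omega)<\infty$ is flexible.
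\end{theorem}

\begin{proof}
We use induction on the transcendence degree $n$. For $n=0$ there is nothing to prove.

\emph{Step 1: reduction to a line.} Take lifts of a transcendence basis of $\kappa(v)/k$, and elements whose values form a basis of $\Gamma_v\otimes\bfQ$. There are at most $n-1$ of these elements. So they lie in a subfield $K_0$ of transcendence degree $n-1$. Put $y=v|_{K_0}$. Then $\kappa(v)/\kappa(y)$ is algebraic and $\Gamma_v/\Gamma_y$ is torsion.

Let $L=K_0^a\cap K^h$. By Hensel's lemma, $L$ has residue field $\kappa(v)$. It also has value group $\Gamma_v$. Indeed, for $f\in K^*$ there are $e\ge1$ and $c\in L$ such that $f^e/c$ has residue $1$. Then $f^e/c$ is an $e$-th power in $K^h$, and so $c$ has an $e$-th root in $L$, of value $v(f)$.

Choose $z\in K$ transcendental over $K_0$. The extension $K^h/L(z)^h$ is algebraic and immediate, hence trivial. So $K\subseteq K_1(z)^h$ for some finite extension $K_1\subseteq L$ of $K_0$. Applying Lemma~\ref{lem-hensel} to $KK_1/K$ and to $KK_1/K_1(z)$, we may assume that $K=K_0(z)$ and $\omega=\omega_0\wedge dz$.

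By Lemma~\ref{lem-A}(3), $A(y,\omega_0)$ and $\Lambda=\lambda(v)$ are finite. If $\Lambda$ were attained at $a$, then $v$ would be the disc $y_{a,\Lambda}$. It would then have a value that is not torsion over $\Gamma_y$, or a residue that is transcendental over $\kappa(y)$. So $v$ is of limit type.

Let $\varphi_1,\dots,\varphi_r$ and $\eps$ be given. By Lemma~\ref{lem-poly}, we may assume that the $\varphi_i$ are polynomial.

\emph{Step 2: all atoms vanish.} Take $w=v_s|_K$ with $s$ close to $\Lambda$. Then $g=\Lambda-s$ by Lemma~\ref{lem-A}(3), and $\varphi_i(v)-\varphi_i(w)=o(g)$. Since $v_s$ has a center in $L$, the field $\kappa(w)$ embeds in a simple transcendental extension of $\kappa(v)$.

\emph{Step 3: some atom is positive.} It is enough to find $w$ on $K_1(z)$, for a finite extension $K_1\subseteq L$ of $K_0$, and to restrict it. An affine change of $z$ only changes $\omega_0$. So by Lemma~\ref{lem-conc} we may assume that a weight $\varphi_0$ is concentrated at $v$. By Proposition~\ref{prop-noatom}, $y$ is not Abhyankar. By induction, $y$ is flexible.

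For a small rational number $\tau>0$, the weights
\[
\chi=\varphi_0+\tau\sum_{i=0}^r\varphi_i,\qquad\chi^{\pm}_i=\chi\pm\tau\varphi_i\quad(0\le i\le r)
\]
are admissible and have atoms $>1$. By Proposition~\ref{prop-max}(1), $V_\chi$ and the $V_{\chi_i^\pm}$ are weights on $K_0$. Apply the flexibility of $y$ to them, with a small $\eps'>0$. We get $y'\in\Val(K_0)$ with $g'=A(y,\omega_0)-A(y',\omega_0)\in(0,\eps']$.

By Proposition~\ref{prop-max}(2), there is a disc $y'_{a,s}$, with $a$ in the henselization of $(K_0,y')$, such that $\chi(y'_{a,s})-s\ge V_\chi(y')-\eps'g'$. Let $w$ be its restriction to $K$. Then $\kappa(w)$ embeds in a simple transcendental extension of $\kappa(y')$, hence in a purely transcendental extension of $\kappa(v)$.

Write $\Delta\varphi=\varphi(w)-\varphi(v)$. Lemma~\ref{lem-tip} computes all our fiberwise maxima at $y$, and gives
\[
|\Delta\chi-(s-\Lambda)|\le2\eps'g',\qquad\Delta\chi_i^\pm-(s-\Lambda)\le\eps'g'.
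\]
Subtracting, we find $\tau|\Delta\varphi_i|\le3\eps'g'$ for $0\le i\le r$. Hence $|\Delta\chi|$ and $|s-\Lambda|$ are at most $C\eps'g'$, where $C$ depends only on $\tau$ and $r$. By Lemma~\ref{lem-A}(3),
\[
g=A(v,\omega)-A(w,\omega)=g'-(s-\Lambda)\in\big[(1-C\eps')g',\,(1+C\eps')g'\big].
\]
For $\eps'$ small enough, $w$ has all the required properties.
\end{proof}

\section{$F$-valuations computing jumping numbers}\label{sec-JM}

The next statement is the form of the conjecture that does not mention a graded sequence (cf. \cite[Theorem 7.8]{JM12}).

\begin{theorem}\label{thm-criterion}
Let $\fk q$ be a nonzero ideal and $v$ a nontrivial $F$-valuation on $X$ with $A(v)<\infty$. If $A(w)+w(\fk q)\ge A(v)+v(\fk q)$ for every $F$-valuation $w\ge v$, then $v$ is quasi-monomial.
\end{theorem}

\begin{proof}
Let $\xi$ be the center of $v$. Write $\widehat{\cal O}_{X,\xi}=k[[x_1,\dots,x_n]]$, with a coefficient field $k\supseteq F$ and maximal ideal $\fk m$. By \ref{V3}, the valuations of finite log discrepancy centered at $\xi$ correspond to those centered at the origin of $\mathbf A^n_k$, and we identify them. By Lemma~\ref{lem-A}(1), $A(v)=A(v,dx_1\wedge\dots\wedge dx_n)$. Suppose that $v$ is not quasi-monomial. Then it is flexible as a valuation of $k(x)/k$.

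Fix an integer $C$ with $Cv(\fk m)\ge1$. Let $W_m$ be the space of polynomials $f$ of degree $\le Cm$ with $v(f)\ge m$. It generates the ideal $\{f\in k[x]\colon v(f)\ge m\}$, and $W_m^2\subseteq W_{2m}$. So $\varphi(w)=\lim_j2^{-j}w(W_{2^j})$ is a weight. We have $\varphi(v)=1$. If $w$ is centered at the origin, then $w\ge\varphi(w)v$, as one sees by testing on powers of a polynomial.

Choose $f\in\fk q\widehat{\cal O}_{X,\xi}$ with $v(f)=v(\fk q)$. Choose a polynomial $f_0\equiv f\pmod{\fk m^N}$, where $Nv(\fk m)>2v(f)+2$. Put $S=A(v)+v(\fk q)$. Apply flexibility to $\varphi$ and to the weights defined by $f_0,x_1,\dots,x_n$, with $\eps<1/(1+S)$ so small that the resulting valuation $w$ has $w(\fk m)\ge v(\fk m)/2$.

Then $w$ is centered at the origin, and it is an $F$-valuation by Lemma~\ref{lem-Fval}(1). We have $A(w)=A(v)-g$ and $w(\fk q)\le w(f)=w(f_0)\le v(\fk q)+\eps g$. The valuation $w'=w/(1-\eps g)$ satisfies $w'\ge v$ and
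\[
A(w')+w'(\fk q)\le\frac{S-g+\eps g}{1-\eps g}<S .
\]
This contradicts the hypothesis.
\end{proof}

If the words ``$F$-valuation'' are replaced by ``valuation'', the same proof gives the original strong conjecture.

\begin{theorem}\label{thm-JM}
Suppose that $\lct_F^{\fk q}(\fk a_\bullet)<\infty$. Every $F$-valuation computing it is quasi-monomial. If $F$ is large, such a valuation exists, and $\lct_F^{\fk q}(\fk a_\bullet)=\sup_mm\cdot\lct_F^{\fk q}(\fk a_m)$.
\end{theorem}

\begin{proof}
If $w\ge v$, then $w(\fk a_\bullet)\ge v(\fk a_\bullet)$. So a computing valuation satisfies the hypothesis of Theorem~\ref{thm-criterion}.

Let $F$ be large. By homogeneity, $1/\lct_F^{\fk q}(\fk a_\bullet)$ is the supremum of $v(\fk a_\bullet)$ on the compact set $\cal K$ of Lemma~\ref{lem-Fval}(2). This function is the decreasing limit of the continuous functions $v(\fk a_{j!})/j!$. So it attains its maximum, and this maximum is the limit of their maxima.
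\end{proof}

Following \cite{BGZ25}, let $\fk a^v_\bullet$ be the sequence of valuation ideals of $v$. Call $v$ a \emph{Zhou $F$-valuation} related to $\fk q$ if it is maximal among the $F$-valuations with $\lct_F^{\fk q}(\fk a^v_\bullet)\le1$.

\begin{corollary}
If $F$ is large, every Zhou $F$-valuation is quasi-monomial.
\end{corollary}

\begin{proof}
Let $w$ compute $\lct_F^{\fk q}(\fk a^v_\bullet)$, normalized by $w(\fk a^v_\bullet)=1$. Then $w\ge v$ by \cite[Lemma 2.4]{JM12}, and $\lct_F^{\fk q}(\fk a^w_\bullet)\le A(w)+w(\fk q)\le1$. By maximality $v=w$, and $w$ is quasi-monomial.
\end{proof}

\section{Analytic counterpart}\label{sec-analytic}

Let $F=\bfR$ and $X=\Spec\bfR\{x_1,\dots,x_n\}$. A real valuation $v$ extends uniquely to $\bfC\{x\}$, by $v(f+ig)=\min\{v(f),v(g)\}$. The extension has the same log discrepancy by \ref{V1}, because the log-smooth pairs defined over $\bfR$ are cofinal.

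Let $\varphi$ be psh on a ball around $o$, and put $\fk b_m=\cal J(m\varphi)_o$. We use two known facts.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item\label{P1} If $A(v)<\infty$, the limit $v(\varphi)=\lim v(\fk b_m)/m$ exists, and
\[
v(\varphi)-A(v)/m\le v(\fk b_m)/m\le v(\varphi).
\]
See \cite[Proposition 3.12]{JM14} and \cite[Proposition 6.5]{JM12}.
\item\label{P2} On a fixed smaller ball, $\varphi\le\frac1m\log\max_l|\sigma_{m,l}|+C_m$ for every $m$. Here the $\sigma_{m,l}$ are finitely many holomorphic functions on the original ball, with germs in $\fk b_m$. This is Demailly's approximation theorem \cite{Dem92,DK01}.
\end{enumerate}

\subsection{From complex to real integrability}
The point of the next proposition is that $\theta$ does not depend on $f$ or $\Phi$.

\begin{proposition}\label{prop-restrict}
There is $\theta=\theta(n)>0$ with the following property. Let $f$ be holomorphic and $\Phi$ psh near $o\in\bfC^n$. If $|f|^2e^{-2\Phi}$ is integrable near $o$, then $(|f|e^{-\Phi})^\theta$ is integrable on $\bfR^n$ near $o$.
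\end{proposition}

\begin{proof}
We first work in one variable. Let $\Phi<0$ be subharmonic on $\{|\zeta|<8\}$, and let $f$ be a monic polynomial of degree $N$. Assume that
\[
I\coloneqq\int_{|\zeta|<8}|f|^2e^{-2\Phi}|\operatorname{Im}\zeta|^{n-1}<\infty .
\]
We claim that
\begin{equation}\label{eq-onevar}
\int_{-1}^1(|f|e^{-\Phi})^\theta\,dx\le CI .
\end{equation}
Here and below, $C$ denotes constants depending only on $n$ and $N$.

Put $M=1-\sup_{|\zeta|<1}\Phi\ge1$. Integrating over the unit disc gives $e^{2M}\le CI$. Let $\mu$ be the Riesz measure of $\Phi$ on $\{|\zeta|<4\}$, and write $\Phi=\int\log|\zeta-a|\,d\mu(a)+h$ there. By Jensen's formula and Harnack's inequality, there is an absolute constant $C_0$ such that $\mu$ has mass at most $C_0M$ and $|h|\le C_0M$ on $\{|\zeta|\le3\}$.

For $x\in[-1,1]$, put $Q(x)=1+\int|x-a|^{-1/2}d\mu(a)$. Then $\int_{-1}^1Q\le CM\le CI^{1/2}$. Suppose that $Q(x)<\infty$, and put $r=Q(x)^{-2}\le1$. Since $\log(1+t)\le\sqrt t$, for $|\zeta-x|\le r$ we have
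\[
\Phi(\zeta)\le\Phi(x)+r^{1/2}Q(x)+2C_0M=\Phi(x)+1+2C_0M .
\]
All norms on polynomials of degree $\le N$ are equivalent. So by scaling,
\[
r^{n+1}|f(x)|^2\le C\int_{|\zeta-x|<r}|f|^2|\operatorname{Im}\zeta|^{n-1}.
\]
Together these inequalities give
\[
|f(x)|e^{-\Phi(x)}\le CI^{1/2}e^{2C_0M}Q(x)^{n+1}\le CI^{1/2+C_0}Q(x)^{n+1}.
\]
Take $\theta=\min\{1/(n+1),\,1/(1+2C_0)\}$. As $CI\ge1$ and $Q\ge1$, we get $(|f|e^{-\Phi})^\theta\le CI^{1/2}Q$. Integrating proves \eqref{eq-onevar}.

In $n$ variables we may assume that $\Phi<0$ and $f\neq0$. Write a point of $\bfC^n$ as $x+\zeta e$, where $e\in\bfR^n$ is a unit vector, $x\in\bfR^n$ is orthogonal to $e$, and $\zeta\in\bfC$. These are polar coordinates in the imaginary part, so Lebesgue measure is a multiple of $|\operatorname{Im}\zeta|^{n-1}dx\,dA(\zeta)\,de$. By Fubini's theorem, we can fix $e$ such that $|f|^2e^{-2\Phi}|\operatorname{Im}\zeta|^{n-1}$ is integrable in $(x,\zeta)$ near $0$, and $f$ does not vanish identically on $\bfC e$. By Weierstrass preparation, $f(x+\zeta e)$ is a unit times a monic polynomial in $\zeta$. Rescale $\zeta$, apply \eqref{eq-onevar} for almost every small $x$, and integrate in $x$.
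\end{proof}

\subsection{The real integrability exponent}

\begin{theorem}\label{thm-analytic}
Suppose that $\varphi$ has positive Lelong number at $o$. Let $c$ be the infimum of $(A(v)+v(\fk q))/v(\varphi)$ over the real valuations with $A(v)<\infty$ and $v(\varphi)>0$. Then the infimum is attained, every minimizer is quasi-monomial, and $c=c^{\fk q}_{\bfR}(\varphi)$. Moreover, for every small neighborhood $U$ of $o$ in $\bfR^n$,
\begin{equation}\label{eq-volume}
\liminf_{r\to0}\ r^{-1}\Vol\{x\in U\colon c\varphi-\log|\fk q|<\log r\}>0 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: minimizers.} The order at $o$ is a real valuation, so $c<\infty$. By \ref{P1}, $v\mapsto v(\varphi)$ is continuous on the compact set $\cal K$ of Lemma~\ref{lem-Fval}(2). So the infimum is attained. Since $w\ge v$ implies $w(\varphi)\ge v(\varphi)$, every minimizer is quasi-monomial by Theorem~\ref{thm-criterion}.

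\emph{Step 2: $c_{\bfR}^{\fk q}(\varphi)\ge c$.} Let $0<c_1<c_2<c$, and choose $m$ with $c_1/c_2+c_1/(\theta m)\le1$. Let $\fk b\subseteq\bfR\{x\}$ be generated by the real and imaginary parts of generators of $\fk b_m$. Then $|\fk b|$ and $|\fk b_m|$ are comparable on $\bfR^n$, and $v(\fk b)=v(\fk b_m)$ for real $v$.

Take a projective log resolution of $\fk b\cdot\fk q$. Let $E$ be a component of its divisor passing through a real point over $o$. As $E$ is regular, $\ord_E$ is real. By \ref{P1},
\[
A(\ord_E)+\ord_E(\fk q)\ge c\cdot\ord_E(\fk b)/m .
\]
A change of variables shows that $|\fk q||\fk b|^{-c_2/m}$ is integrable on $\bfR^n$ near $o$. Now write
\[
|\fk q|e^{-c_1\varphi}=\big(|\fk q||\fk b|^{-c_1/m}\big)\cdot\big(|\fk b|e^{-m\varphi}\big)^{c_1/m}.
\]
The first factor is in $L^{c_2/c_1}$, because $|\fk q|$ is bounded. The second is in $L^{\theta m/c_1}$, by Proposition~\ref{prop-restrict}. By H\"older's inequality the product is integrable.

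\emph{Step 3: a real point on the stratum.} Let $v$ be a minimizer. Choose a projective log-smooth pair $\pi\colon(Y,D)\to X$ that resolves $\fk q$, such that $v$ is monomial at the generic point $\xi$ of a stratum $Z$. The field $\kappa(\xi)\subseteq\kappa(v)$ has an ordering. The convex hull of $\bfR$ in it is a valuation ring with residue field $\bfR$. This ring dominates $\bfR\{x\}$, because $\eps\pm f$ are squares whenever $f(o)=0$ and $\eps>0$. Its center on $Z$ is therefore a real point $p$ over $o$.

Take parameters $y_1,\dots,y_n$ at $p$ such that $D\subseteq\{y_1\cdots y_n=0\}$ and $Z=\{y_1=\dots=y_l=0\}$. Put $\alpha_i=v(y_i)>0$ for $i\le l$, and $\alpha_i=0$ for $i>l$. The $y_i$ are holomorphic coordinates at $p$ on the analytification of $Y_{\bfC}$, and they are real on its real locus. Ideals of $\cal O_{Y,p}$ generated by monomials in $y_1,\dots,y_l$ and containing powers of each of them are primary to $(y_1,\dots,y_l)$. Hence, for $f\in\bfC\{x\}$, every monomial $y^\beta$ in the Taylor series of $f\circ\pi$ at $p$ satisfies $\langle\alpha,\beta\rangle\ge v(f)$.

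\emph{Step 4: the volume estimate.} Fix a small $\rho>0$. For $s\le0$, let $H(s)$ be the supremum of $\varphi\circ\pi$ on the polydisc $\{|y_i|\le\rho e^{\alpha_is}\}$. The function $H$ is convex. By \ref{P2}, Step 3 and the Cauchy estimates, $H(s)\le s\,v(\fk b_m)/m+C'_m$ for every $m$. So the slope of $H$ at $-\infty$ is at least $v(\varphi)$, and by convexity
\[
H(s)\le H(0)+v(\varphi)s .
\]
Consider the real box $\Omega_s=\{\frac12\rho e^{\alpha_is}\le y_i\le\rho e^{\alpha_is}\}$. The map $\pi$ is injective on it, with image in $U$. Both $\fk q\cal O_Y$ and the Jacobian of $\pi$ are monomial. So $|\fk q|\circ\pi$ is comparable to $e^{v(\fk q)s}$ on $\Omega_s$, and $\Vol\pi(\Omega_s)$ is comparable to $e^{A(v)s}$. On $\pi(\Omega_s)$,
\[
c\varphi-\log|\fk q|\le\big(c\,v(\varphi)-v(\fk q)\big)s+O(1)=A(v)s+O(1).
\]
This proves \eqref{eq-volume}. It follows that $\Vol\{x\in U\colon|\fk q|e^{-c\varphi}>t\}$ is bounded below by a positive multiple of $1/t$ for large $t$. So $|\fk q|e^{-c\varphi}$ is not integrable on $U$, and $c^{\fk q}_{\bfR}(\varphi)\le c$.
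\end{proof}

\begin{thebibliography}{BGMSYZ}

\bibitem[BGMSYZ]{BGMSYZ} S. Bao, Q. Guan, Z. Mi, X. Sun, Z. Yuan and X. Zhou, \emph{Zhou valuations, asymptotic jumping numbers and quasi-monomiality}, arXiv:2612.49227.

\bibitem[BGZ25]{BGZ25} S. Bao, Q. Guan and L. Zhou, \emph{Algebraic Zhou valuations}, arXiv:2505.19451.

\bibitem[Ber90]{Ber90} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[Bern98]{Bern98} B. Berndtsson, \emph{Prekopa's theorem and Kiselman's minimum principle for plurisubharmonic functions}, Math. Ann. 312 (1998).

\bibitem[BFJ08]{BFJ08} S. Boucksom, C. Favre and M. Jonsson, \emph{Valuations and plurisubharmonic singularities}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem[Bur92]{Bur92} J.-F. Burnol, \emph{Remarques sur la stabilit\'e en arithm\'etique}, Internat. Math. Res. Notices (1992).

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

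\bibitem[DK01]{DK01} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem[EP05]{EP05} A. J. Engler and A. Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem[FJ05]{FJ05} C. Favre and M. Jonsson, \emph{Valuations and multiplier ideals}, J. Amer. Math. Soc. 18 (2005).

\bibitem[GZ15a]{GZ15soc} Q. Guan and X. Zhou, \emph{A proof of Demailly's strong openness conjecture}, Ann. of Math. 182 (2015).

\bibitem[GZ15b]{GZ15eff} Q. Guan and X. Zhou, \emph{Effectiveness of Demailly's strong openness conjecture and related problems}, Invent. Math. 202 (2015).

\bibitem[Igu00]{Igu00} J. Igusa, \emph{An introduction to the theory of local zeta functions}, Amer. Math. Soc., 2000.

\bibitem[JM12]{JM12} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).

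\bibitem[JM14]{JM14} M. Jonsson and M. Musta\c{t}\u{a}, \emph{An algebraic approach to the openness conjecture of Demailly and Koll\'ar}, J. Inst. Math. Jussieu 13 (2014).

\bibitem[Kis78]{Kis78} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978).

\bibitem[Kuh04]{Kuh04} F.-V. Kuhlmann, \emph{Value groups, residue fields, and bad places of rational function fields}, Trans. Amer. Math. Soc. 356 (2004).

\bibitem[MFK94]{MFK94} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, 3rd ed., Springer, 1994.

\bibitem[Pop96]{Pop96} F. Pop, \emph{Embedding problems over large fields}, Ann. of Math. 144 (1996).

\bibitem[Sai07]{Sai07} M. Saito, \emph{On real log canonical thresholds}, arXiv:0707.2308.

\bibitem[Tem16]{Tem16} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Springer, 2016; arXiv:1410.3079.

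\bibitem[Var76]{Var76} A. N. Varchenko, \emph{Newton polyhedra and estimates of oscillatory integrals}, Funct. Anal. Appl. 10 (1976).

\bibitem[Xu20]{Xu20} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).

\end{thebibliography}

\end{document}
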